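# Convex subsets of Bruhat–Tits buildings with Zariski dense stabilizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed convex subsets of a Bruhat–Tits building which are invariant under an unbounded Zariski dense subgroup. For an absolutely simple group over a non-Archimedean local field, we show that either such a subset has discrete Tits boundary, or it lies at finite Hausdorff distance from the building of a group defined over a closed subfield. We deduce that a Zariski dense convex cocompact subgroup is virtually free, or is a uniform lattice in such a group. We also treat products. This gives the non-Archimedean counterpart of the rigidity theorems of Kleiner–Leeb and Quint.

**AMS classification (2020):** 20E42, 20G25, 22E40, 51E24.

## Introduction

**1.** A discrete group of isometries of a non-positively curved space is *convex cocompact* if it acts cocompactly on a non-empty closed convex subset. Symmetric spaces of rank one carry many such groups. In higher rank, B. Kleiner and B. Leeb [KL] proved that a proper closed convex subset of an irreducible symmetric space never has Zariski dense stabilizer. In particular, Zariski dense convex cocompact groups are then uniform lattices, a result also obtained by J.-F. Quint [Q].

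This paper deals with the same problem for Bruhat–Tits buildings. Here the real statement fails, for two reasons. First, buildings contain convex trees, some of which are preserved by Zariski dense free groups (see 4.2). Convex subsets with discrete Tits boundary were studied, in type $A_2$, by A. Balser [Ba]. Secondly, the building of a group over a closed subfield is convex in the building over the whole field. To our knowledge, it was not known whether there are other examples. We prove that a Tits boundary of positive dimension always comes from a subfield, and that a convex cocompact group which does not come from a subfield is virtually free.

**2.** Let $\mathbf G$ be an isotropic, absolutely simple, adjoint group over a local field $K$, with building $X$. We borrow a term from R. Pink [Pi] and call *quasi-model* of $\mathbf G$ a triple $(k,\mathbf H,\varphi)$ consisting of a closed non-discrete subfield $k$ of $K$, an isotropic absolutely simple adjoint $k$-group $\mathbf H$, and an isogeny $\varphi:\mathbf H_K\to\mathbf G$ with non-zero differential. The isogeny is an isomorphism, except possibly for non-simply laced groups in characteristic $2$ or $3$. The building of $\mathbf H$ over $k$ embeds equivariantly in $X$ as a closed convex subset $Y$ (Lemma 1.3).

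**Theorem 1.** — *Let $\Gamma\subset\mathbf G(K)$ be an unbounded Zariski dense subgroup, and let $C\subset X$ be a non-empty $\Gamma$-invariant closed convex subset. Exactly one of the following holds.*

(i) *The points of $\partial C$ are pairwise opposite.*

(ii) *There is a quasi-model $(k,\mathbf H,\varphi)$ with $\operatorname{rank}_k\mathbf H\geqslant2$ such that $\Gamma\subset\varphi(\mathbf H(k))$ and $C$ lies at finite Hausdorff distance from $Y$.*

The group $\Gamma$ is not assumed to be discrete, finitely generated, or cocompact on $C$.

**Theorem 2.** — *A Zariski dense convex cocompact subgroup of $\mathbf G(K)$ is either virtually free, or a uniform lattice in $\varphi(\mathbf H(k))$ for a quasi-model with $\operatorname{rank}_k\mathbf H\geqslant 2$.*

In the second case the group is arithmetic [Ma, Chap. IX]. For $K=\mathbb Q_p$, case (ii) of Theorem 1 reduces to $C=X$, and Theorem 2 says that the group is virtually free or a uniform lattice in $\mathbf G(\mathbb Q_p)$.

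**3.** We work more generally with a product $G=\prod_{i=1}^n\mathbf G_i(K_i)$ of groups as above, over possibly different local fields. We call a subgroup of $G$ *large* if each of its $n$ projections is Zariski dense and unbounded. For a set $B$ of indices, $G_B$ denotes the partial product. Quasi-models of $G_B$ are defined in 1.4.

**Theorem 3.** — *Let $\Gamma\subset G$ be a large convex cocompact subgroup. There exist a partition $\{1,\dots,n\}=B_1\sqcup\dots\sqcup B_m$ and an integer $0\leqslant l\leqslant m$ such that $\Gamma$ has a subgroup of finite index*
$$F_1\times\dots\times F_l\times\Gamma_0,$$
*where $F_j$ is a free convex cocompact subgroup of $G_{B_j}$, and $\Gamma_0$ is a uniform lattice in $\prod_{j>l}\varphi_j(\mathbf H_j(k_j))$ for some quasi-models of the groups $G_{B_j}$, $j>l$. Conversely, any such product is convex cocompact.*

**4.** The proofs have three steps.

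- *Step 1.* Using translates in general position, we show that $\partial C$ is a thick spherical building (Th. 2.2). Its dimension may be smaller than that of $\partial X$, so its Weyl group has to be constructed.
- *Step 2.* We produce unipotent elements preserving each irreducible factor of positive dimension of this building (Prop. 2.4).
- *Step 3.* The stabilizer of such a factor is therefore non-discrete, and Pink's theorem on compact subgroups [Pi] lets us descend the ground field (Th. 3.2).

The strategy of first recognizing a building at infinity is that of [KL]. The transport of asymptote classes of rays used in 3.3 comes from [Le] and [KL]. Step 2 adapts the proof of J. Tits' rigidity theorem [T3, 4.1.1].

We do not classify the convex sets in case (i) of Theorem 1, and we do not determine which free subgroups are convex cocompact.

**Conventions.** Local fields are non-Archimedean, non-discrete, locally compact and of any characteristic. Convex cocompact groups are discrete by definition. We use standard facts on buildings [AB], [BT1], [BT2] and on CAT(0) spaces [BH].

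**Structure of the paper.** Section 1 contains preliminaries. Section 2 carries out Steps 1 and 2. Section 3 proves Theorem 1, and Section 4 proves Theorems 2 and 3.

## 1. Buildings and Zariski dense subgroups

This section fixes notation and collects the facts used later. Throughout, $G=\prod_i\mathbf G_i(K_i)$ is as in the introduction. It acts properly on the product $X=\prod_iX_i$ of the buildings, which is a proper CAT(0) space.

### 1.1. The vectorial building

**(1.1.1)** Let $\mathcal V=\prod_i\mathcal V_i$ be the Euclidean cone over the Tits boundary $\partial X$. Its model apartment is a Euclidean space $V=\bigoplus_iV_i$, with relative root system $\Phi$, Weyl group $W$ and closed dominant chamber $V^+$. Let $w_0$ be the longest element of $W$, and set $\iota=-w_0$.

We write $\theta:\mathcal V\to V^+$ for the type map, and also $\theta:V\to V^+$ for the map sending a vector to its dominant conjugate. A *chart* is a type-preserving isometry $f$ from $V$ onto an apartment of $\mathcal V$. The sets $f(V^+)$ are the *chambers*. The points $f(v)$ and $f(-v)$ are called *opposite*, and so are the chambers $f(V^+)$ and $f(-V^+)$.

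A *convex cone* in $\mathcal V$ is a subset whose preimage under every chart is a convex cone containing $0$. If $C\subset X$ is closed and convex, then the cone over $\partial C$ is a convex cone.

For any essential finite reflection group, two dominant vectors have non-negative scalar product. The product is positive if the group is irreducible and the vectors are non-zero.

**(1.1.2)** For $x\in\mathcal V$, let $U_x\subset G$ be the group of rational points of the unipotent radical of the parabolic subgroup fixing $x$. It fixes pointwise every chamber containing $x$, and it acts transitively on the points opposite to $x$.

If $x=f(v)$, then $U_x$ is the product, in any fixed order, of the root groups attached to $f$ and to the non-divisible roots $\alpha$ with $\alpha(v)>0$. An element of $U_x$ fixes $f(v')$ if and only if its components with $\alpha(v')<0$ are trivial [BoT, §3].

### 1.2. Rays and lines

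Let $\xi\in\partial X$. Each element of $U_\xi$ fixes a subray of any given ray ending at $\xi$, as one sees by decomposing it relative to an apartment containing the ray.

Let $\xi'$ be opposite to $\xi$. For $y\in X$, there is a unique line $L(y)$ with ends $\xi',\xi$ which shares a subray with $[y,\xi)$. To obtain it, choose an apartment $A$ containing $[y,\xi)$ and an element $u\in U_\xi$ sending the opposite of $\xi$ in $\partial A$ to $\xi'$. Then apply $u$ to the line of $A$ extending $[y,\xi)$.

The lines $L(y)$ and $L(y')$ are parallel, at distance at most $d(y,y')$. If $C$ is closed and convex, $y\in C$ and $\xi,\xi'\in\partial C$, then $L(y)\subset C$.

Finally, any ray has a subray lying in an apartment whose boundary contains $\xi$. Indeed, let $\eta$ be the end of the ray, and let $\eta'$ be its opposite in an apartment at infinity containing $\eta$ and $\xi$. A subray lies in the union of the lines from $\eta'$ to $\eta$. This union is the extended building of a Levi subgroup, and $\xi$ belongs to its boundary. Any of its apartments which contains a ray from a point of the subray to $\xi$ is suitable.

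### 1.3. Large subgroups

**Lemma 1.1.** — *Let $\Gamma\subset G$ have Zariski dense projections, and let $c,c_1,\dots,c_q$ be chambers of $\mathcal V$. There exists $\gamma\in\Gamma$ such that $\gamma c$ is opposite to $c_1,\dots,c_q$.*

***Proof.*** The condition is that the $i$-th component of $\gamma$ avoids a proper Zariski closed subset of $\mathbf G_i$, for each $i$. Give $\Gamma$ the topology induced by the product of the Zariski topologies. This topology is Noetherian and invariant under translations. The irreducible components are therefore disjoint, and the one containing $1$ is a subgroup of finite index. This subgroup still has Zariski dense projections. Being irreducible, it is not covered by $n$ proper closed subsets. $\square$

The next lemma is classical; the argument is that of [T2, §2].

**Lemma 1.2.** — *If $\Gamma$ is large, then for each $i$ some element of $\Gamma$ acts on $X_i$ as a hyperbolic isometry.*

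***Proof.*** Choose a non-trivial absolutely irreducible representation $\rho$ of $\mathbf G_i$ over a finite extension of $K_i$. If all elements of $\Gamma$ are elliptic on $X_i$, their traces under $\rho$ have absolute value at most $1$. By Burnside's theorem, $\rho(\Gamma)$ spans the matrix algebra. The non-degeneracy of the trace form then shows that $\rho(\Gamma)$ is bounded. Since $\rho$ has finite kernel, the $i$-th projection of $\Gamma$ is bounded, a contradiction. $\square$

### 1.4. Quasi-models

A *quasi-model* $(k,\mathbf H,\varphi)$ of $G$ consists of a local field $k$ with continuous embeddings $k\to K_i$, an isotropic absolutely simple adjoint $k$-group $\mathbf H$, and isogenies $\varphi_i:\mathbf H_{K_i}\to\mathbf G_i$ with non-zero differential. We set $H=\mathbf H(k)$ and denote by $\varphi:H\to G$ the resulting injection. The image in $H$ of the $k$-points of the simply connected cover is denoted by $H^+$; it is a cocompact subgroup.

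**Lemma 1.3.** — *There is a $\varphi$-equivariant map $\mathcal B(\mathbf H,k)\to X$ which multiplies distances by a positive constant. Its image $Y$ is closed and convex.*

***Proof.*** It suffices to find, for each $i$, an equivariant injection into $X_i$ sending apartments affinely into apartments. Such a map is a homothety because the Weyl group of $\mathbf H$ is irreducible.

Functoriality of buildings over local fields provides such an injection $\mathcal B(\mathbf H,k)\to\mathcal B(\mathbf H,K_i)$; see [Ro, V.1.2] and [RTW, 1.3.4]. This settles the case where $\varphi_i$ is an isomorphism.

Otherwise both groups are non-simply laced [Pi, §1], so they split over a finite unramified extension. There, in suitable Chevalley systems, $\varphi_i(x_\alpha(a))=x_{\alpha'}(\pm a^{q_\alpha})$. The induced linear isomorphism $\varphi_*$ of apartments satisfies $\alpha'\circ\varphi_*=q_\alpha\alpha$. It is thus compatible with the filtrations of the root groups and with the actions of the normalizers, so it extends equivariantly to the buildings. An affine map between these apartments which is equivariant under the normalizer is unique. The extension is therefore Galois-equivariant, and we conclude by taking fixed points. $\square$

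In particular, $\varphi$ is a homeomorphism onto a closed subgroup of $G$.

## 2. Invariant convex cones

In this section, $\Gamma\subset G$ has Zariski dense projections and $\Sigma\neq\{0\}$ is a $\Gamma$-invariant convex cone in $\mathcal V$. We show that $\Sigma$ is a building, and we construct unipotent elements preserving it.

### 2.1. A lemma on reflection groups

Consider an essential finite reflection group on a Euclidean space $E$. Let $E^+$ be a closed chamber, with simple roots $\alpha_s$ and fundamental weights $\omega_s$, and define $\theta$ and $\iota$ as above. For $\lambda,\mu\in E^+$, set
$$\lambda*\mu=\theta(\lambda-\iota\mu).$$
This is the type of the sum of two vectors of types $\lambda$ and $\mu$ lying in opposite chambers.

**Lemma 2.1.** — *Let $\Lambda\subset E^+$ be a closed subset which spans $E$ and is stable under positive scalars and under $*$. Then $\Lambda$ contains every $\omega_s$.*

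***Proof.*** The *support* of a vector is the set of indices of its non-zero coordinates in the basis $(\omega_s)$.

*First step: moving inside a face.* Let $\lambda\in\Lambda$ have support $A$, and let $p$ be the orthogonal projection onto $E_A=\sum_{s\in A}\mathbb R\omega_s$. Let $\mu\in\Lambda$, and let $t>0$ be such that $\lambda-tp(\iota\mu)$ is dominant with support $A$. We claim that this vector belongs to $\Lambda$.

Let $W'$ be the group generated by the simple reflections outside $A$. The vector $\nu=\iota\mu-p(\iota\mu)\in E_A^\perp$ is $W'$-dominant. Put $\varepsilon=t/N$, $\lambda_0=\lambda$ and $\lambda_{h+1}=\lambda_h*(\varepsilon\mu)$. For large $N$ and $h\leqslant N$, we show by induction that
$$\lambda_h=\lambda-h\varepsilon\,p(\iota\mu)+\nu_h,\qquad |\nu_h|^2\leqslant h\varepsilon^2|\nu|^2,$$
where $\nu_h\in E_A^\perp$ is $W'$-dominant.

Let $\nu_{h+1}$ be the $W'$-dominant conjugate of $\nu_h-\varepsilon\nu$. It satisfies the bound because $\langle\nu_h,\nu\rangle\geqslant0$. The vector $\lambda-(h+1)\varepsilon p(\iota\mu)+\nu_{h+1}$ is conjugate to $\lambda_h-\varepsilon\iota\mu$. The roots $\alpha_s$ with $s\notin A$ are non-negative on it. Those with $s\in A$ are positive on it for large $N$, uniformly in $h$, since $|\nu_{h+1}|\leqslant t|\nu|/\sqrt N$. This vector is therefore $\lambda_{h+1}$. Letting $N\to\infty$ proves the claim.

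*Second step: the support of any non-zero element of $\Lambda$ contains some $s$ with $\omega_s\in\Lambda$.* We may assume that the element $\lambda$ has minimal support $A$ among the non-zero elements of $\Lambda$. For $\mu\in\Lambda$, the vector $p(\iota\mu)$ is dominant, because $\nu$ is a non-negative combination of the $\alpha_s$ with $s\notin A$. If $p(\iota\mu)\notin\mathbb R\lambda$, the half-line $\lambda-tp(\iota\mu)$ leaves the open face at a non-zero point of smaller support. This point lies in $\Lambda$ by the first step and closedness, which contradicts minimality. Hence $E_A=p(E)=\mathbb R\lambda$.

*Third step: the set $J=\{s:\omega_s\in\Lambda\}$ is stable under $\iota$.* We work in one irreducible component on which $\iota\neq1$. If it is dihedral, the segment from $\omega_s$ to $-\iota\omega_s$ crosses a half-line of the other type, and we are done. Otherwise its type is $A_n$, $D_n$ or $E_6$, and we normalize the weights as in [Bou].

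The minuscule weights, including $0$, represent the classes of the weight lattice modulo the root lattice. If $\omega$ and $\omega'$ are minuscule, every root takes a value in $\{-1,0,1\}$ on $\omega-\iota\omega'$. So $\omega*\omega'$ is minuscule, of class $[\omega]+[\omega']$. The classes of the minuscule weights in $\Lambda$ therefore form a subgroup, and this set of weights is stable under $\iota$.

There remains the pair $\omega_3,\omega_5$ in type $E_6$. By symmetry, assume $\omega_3\in\Lambda$. The vector $\omega_3-\omega_5$ has squared length $4/3$, so $\omega_3*\omega_3$ is $\omega_1$ or $\omega_6$. Both then belong to $\Lambda$. The vector $\omega_3-2\omega_6$ has squared length $10/3$ and class $[\omega_5]$. The only dominant weights of this length are $\omega_3$ and $\omega_5$, so $\omega_3*(2\omega_1)=\omega_5$.

*Conclusion.* Suppose that some index is not in $J$. Choose $\lambda\in\Lambda$ whose support is not contained in $J$. By the third step we can remove its coordinates in $J$ one at a time, staying in $\Lambda$. The result contradicts the second step. $\square$

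### 2.2. The building structure

Set $\Lambda=\theta(\Sigma)$. Let $E\subset V$ be the span of $\Lambda$, and put $E^+=E\cap V^+$.

**Theorem 2.2.** —

(i) *The traces on $E$ of the walls not containing $E$ are the mirrors of an essential finite reflection group $W_E$, whose elements are induced by elements of $W$. The cone $E^+$ is a chamber of $W_E$, and $\Lambda=E^+=\iota E^+$.*

(ii) *The set $\Sigma$ is the cone over a thick spherical building with Weyl group $W_E$. Its apartments are the sets $f(E)$ contained in $\Sigma$, where $f$ is a chart. Each of its chambers is the set of points with type in $E$ in the closed facet of $\mathcal V$ of any of its interior points.*

To avoid confusion with $\mathcal V$, we call the apartments of $\Sigma$ *flats* and its chambers *sectors*.

***Proof.*** For a chamber $c$ of $\mathcal V$, let $R_c$ be the convex cone $\theta(\Sigma\cap c)$. Given $\mu\in\Lambda$, Lemma 1.1 provides a chart $f$ with $f(V^+)=c$ and $f(-\iota\mu)\in\Sigma$. By convexity, $\Lambda$ is stable under $*$. Subtracting one term at a time, we also get
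$$\lambda\in R_c,\quad\mu\in\operatorname{conv}(\Lambda),\quad\lambda-\iota\mu\in V^+\quad\Longrightarrow\quad\lambda-\iota\mu\in R_c.\tag{1}$$
The intermediate differences are dominant, since each is the final one plus a dominant vector.

*First step: regular points.* For $\mu\in V^+$, let $Z(\mu)$ be the set of simple roots vanishing on $\mu$. Choose $\lambda\in\Lambda$ such that $I=Z(\lambda)$ has minimal cardinality.

For $\mu\in\Lambda$ and small $\varepsilon>0$, the roots vanishing on $\lambda-\varepsilon\iota\mu$ form the subsystem with basis $I\cap Z(\iota\mu)$. The type of this vector lies in $\Lambda$, so minimality gives $I\subset Z(\iota\mu)$. Taking $\mu=\lambda$, we get $\iota I=I$. Hence all of $\Lambda$ is annihilated by $I$. We call a point of $\Sigma$ *regular* if its type has zero set exactly $I$.

If $c$ contains a regular point of type $\lambda'$, then $\lambda'-\varepsilon\iota\mu\in R_c$ for small $\varepsilon$, by (1). It follows that $\iota E=E$ and that $R_c$ has non-empty interior in $E$.

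*Second step: the reflection group.* Fix such a chamber $c$, and choose a chart with $f(V^+)=c$ and $f(-V^+)\in\Gamma c$. Then $f(R_c+w_0R_c)\subset\Sigma$.

Consider the hyperplane arrangement induced on $E$. A generic segment from the interior of $R_c$ to that of $w_0R_c$ crosses each of its hyperplanes exactly once, and one at a time. Let $E_0=E^+,E_1,\dots,E_q=-E^+$ be the closed regions that it meets.

On $E_h$, the map $\theta$ coincides with some $v_h\in W$. This element sends an open subset of $E$ into $\Lambda$, so $v_hE=E$ and $v_hE_h=E^+$. The element $v_h^{-1}v_{h+1}$ fixes $E_h\cap E_{h+1}$ pointwise and sends $E_{h+1}$ to $E_h$. It thus induces on $E$ the reflection in the separating hyperplane.

These reflections preserve the arrangement, so they generate a finite group $W_E$ with exactly these mirrors [Bou, V.3]. The group is essential, and $E^+$ is one of its chambers. The maps $\theta$ and $\iota$ of $W_E$ are the restrictions of those of $W$.

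*Third step: sectors.* Lemma 2.1, applied to the closure of $\Lambda$, shows that $\operatorname{conv}(\Lambda)$ contains the interior of $E^+$. Let $c$ contain a regular point, and let $\rho$ be interior to $R_c$. For $\nu\in E^+$ and small $\varepsilon>0$, we have $\rho+\varepsilon\nu\in R_c$ and $\iota\rho\in\operatorname{conv}(\Lambda)$. By (1), $\varepsilon\nu\in R_c$. Thus $R_c=E^+$, and (i) is proved.

Define the sectors to be the sets $\Sigma\cap c$ containing a regular point. They have the description given in (ii). Every $x\in\Sigma$ lies in a sector. Indeed, write $x=f(\nu)$ with $\nu$ dominant and $f(-\iota\lambda)\in\Sigma$. For small $\varepsilon$, the point $f(\nu-\varepsilon\iota\lambda)$ is regular and its closed facet contains $x$.

*Fourth step: the building axioms.* Two sectors lying in opposite chambers span a flat. By Lemma 1.1, every sector therefore lies in a flat.

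Let $\sigma,\tau$ be sectors. Choose a chart $f$ whose image contains both, with $\sigma=f(E^+)$. The convex cone $f^{-1}(\Sigma)$ is contained in a finite union of conjugates of $E$, and it contains $E^+$. It is therefore contained in $E$, and $\tau=f(wE^+)$ for some $w\in W_E$. We show by descending induction on the length $\ell(w)$ that $\sigma$ and $\tau$ lie in a flat. This is clear if $w$ is the longest element.

Otherwise, choose a simple reflection $s$ with $\ell(ws)>\ell(w)$, and put $p=wE^+\cap wsE^+$. Let $\tau'\neq\tau$ be a sector containing $f(p)$. Choose a chart $f'$ with $\sigma=f'(E^+)$ and $\tau'\subset f'(E)$. On $D=\operatorname{conv}(E^+\cup p)$, the map $f'^{-1}f$ is an isometry fixing $E^+$, hence the identity. Since $D$ contains interior points of $wE^+$, we get $\tau=f'(wE^+)$, and then $\tau'=f'(wsE^+)$. By induction, a flat contains $\sigma$ and $\tau'$. It contains $f(D)$, hence $\tau$.

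The transition map between two flats is a type-preserving isometry between convex cones in $E$. At each point it agrees with some element of the finite group $W_E$, so it agrees everywhere with one of them. This proves that $\Sigma$ is a building.

Finally, let $\sigma\neq\sigma'$ share a panel. Lemma 1.1 gives a sector $\tau$ opposite to both. In the flat spanned by $\sigma$ and $\tau$, the other sector on this panel is not opposite to $\tau$, so it differs from $\sigma$ and $\sigma'$. The building is thick. $\square$

### 2.3. Splitting and root elements

**(2.3.1)** Let $E=E_1\oplus\dots\oplus E_m$ now denote the decomposition into irreducible components under $W_E$. Let $B_j$ be the set of indices $i$ such that $E_j$ has non-zero projection on $V_i$.

**Proposition 2.3.** — *The sets $B_j$ are disjoint, and $\Sigma$ is the product of its projections $\Sigma_j\subset\mathcal V_{B_j}$. For each $i\in B_j$, the stabilizer of $\Sigma_j$ in $G_{B_j}$ projects injectively to $\mathbf G_i(K_i)$.*

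***Proof.*** The cones $E_j\cap E^+$ are dominant and mutually orthogonal, so the $B_j$ are disjoint by (1.1.1). A sector containing a point then contains its projections on the $\mathcal V_{B_j}$. The product decomposition follows by convexity.

For $i\in B_j$, the kernel of $E_j\to V_i$ is $W_E$-invariant, hence zero. Any two points lie in a flat, so $\Sigma_j\to\mathcal V_i$ is injective. An element of the stabilizer with trivial $i$-th component therefore fixes $\Sigma_j$ pointwise. By Zariski density, each of its components then lies in all conjugates of a proper parabolic subgroup, and so is trivial. $\square$

**(2.3.2)** A *half-flat* is a closed half-space of a flat bounded by a mirror. We call $u\in G$ a *root element* of $\Sigma$ if $u\Sigma=\Sigma$ and if, for some half-flat $a$, we have $u\in U_\zeta$ for every interior point $\zeta$ of $a$.

**Proposition 2.4.** — *Assume that $W_E$ is irreducible and that $\dim E\geqslant2$. The root elements generate a group which is transitive on the sectors of $\Sigma$.*

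***Proof.*** Let $\tau\neq\tau'$ share a panel, and let $\sigma$ be a third sector on this panel. Choose a flat $\mathbb A=f(E)$ containing $\sigma$ and $\tau$, and let $a$ be its half containing $\sigma$ but not $\tau$. There is a flat $\mathbb A'$ containing $a\cup\tau'$. It suffices to find a root element which fixes $a$ and sends $\mathbb A$ to $\mathbb A'$.

Let $x$ be interior to $\sigma$. Choose $u\in U_x$ sending the opposite of $x$ in $\mathbb A$ to its opposite in $\mathbb A'$. By the description of sectors, $u\mathbb A=\mathbb A'$. The isometric embedding $u^{-1}:a\to\mathbb A$ is the identity on $\sigma$, hence on $a$.

By (1.1.2), $u$ involves only roots which are positive at $x$ and non-negative on $a$. Such roots are positive at every interior point $\zeta$ of $a$, so $u\in U_\zeta$. It remains to prove that $u\Sigma=\Sigma$.

Since $W_E$ is irreducible of rank at least $2$, some sector $\sigma_0\subset a$ has no panel in the boundary of $a$. Each sector adjacent to $\sigma_0$ contains an interior point of $a$, and is thus fixed by $u$. So the convex cone $\Sigma'=\Sigma\cap u^{-1}\Sigma$ contains $\mathbb A$ and all sectors adjacent to $\sigma_0$. It contains a sector as soon as it contains one of its interior points.

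Call a sector *good* if $\Sigma'$ contains it, all adjacent sectors, and some opposite sector. We have just seen that $\sigma_0$ is good.

Let $\rho$ be good and let $\rho'\subset\Sigma'$ be opposite to it. Any sector on a panel of $\rho'$ is the projection of a sector on the opposite panel of $\rho$, so it lies in $\Sigma'$ by convexity. Hence $\rho'$ is good.

Now let $\rho_1$ be adjacent to $\rho$. By thickness, some sector $\rho''$ on the corresponding panel of $\rho'$ is opposite to both $\rho$ and $\rho_1$. Applying the previous argument twice, we see that $\rho''$ is good, and then that $\rho_1$ is good.

All sectors are therefore good, and $u\Sigma\subset\Sigma$. Exchanging $\mathbb A$ and $\mathbb A'$ gives the same inclusion for $u^{-1}$. $\square$

## 3. Descent of the ground field

We now use the topology of the fields $K_i$ to identify the buildings found in Section 2, and we prove Theorem 1.

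### 3.1. Non-discrete closed subgroups

**(3.1.1)** We recall [Pi, Main Theorem 0.2]. Set $F=\prod_iK_i$, view the $\mathbf G_i$ as a group $\mathbf G$ over $F$, and use a tilde for simply connected covers. Let $O\subset G$ be a compact subgroup with Zariski dense projections. Commutators lift canonically to $\widetilde{\mathbf G}$, and we let $O'\subset\widetilde{\mathbf G}(F)$ be the closed subgroup generated by the lifted commutators of $O$.

Pink's theorem provides:

- a closed semisimple subring $k\subset F$, over which $F$ is finite;
- an absolutely simple adjoint group $\mathbf H$ over $k$;
- an isogeny $\varphi:\mathbf H_F\to\mathbf G$ with nowhere vanishing differential,

such that $O'$ is the image under $\widetilde\varphi$ of an open subgroup of $\widetilde{\mathbf H}(k)$. The ring $k$ is unique, and the pair $(\mathbf H,\varphi)$ is unique up to unique isomorphism.

We also need the fact that an open subgroup $\Omega$ of $\widetilde{\mathbf H}(k)$ has open commutator subgroup. The images of the operators $\operatorname{Ad}(g)-1$ span the Lie algebra of a simply connected group, since their sum contains the root vectors and the coroots. By Zariski density, finitely many $g\in\Omega$ suffice. The product of the corresponding maps $x\mapsto gxg^{-1}x^{-1}$, in independent variables, is then a submersion at the identity.

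**(3.1.2)** The uniqueness statement allows us to pass to non-compact groups.

**Proposition 3.1.** — *Let $S\subset G$ be a large, closed, non-discrete subgroup which projects injectively to every factor. There is a quasi-model of $G$ such that $\varphi(H^+)\subset S\subset\varphi(H)$.*

***Proof.*** Let $O$ be a compact open subgroup of $S$; it is infinite. The identity component of the Zariski closure of its $i$-th projection is non-trivial and independent of $O$. It is normalized by $S$, so it equals $\mathbf G_i$. Pink's theorem thus gives a triple $(k,\mathbf H,\varphi)$ and an open subgroup $\Omega$ with $O'=\widetilde\varphi(\Omega)$.

The image of $\Omega$ in $G$ lies in $O$. If $k$ were not a field, this image would contain a non-trivial element with a trivial component. Hence $k$ is a field.

Let $O_1$ be open in $O$, with preimage $\Omega_1$ in $\Omega$. Then
$$\widetilde\varphi([\Omega_1,\Omega_1])\subset O_1'\subset\widetilde\varphi(\Omega),$$
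so the same triple works for $O_1$. By uniqueness, all compact open subgroups of $S$ have the same triple.

For $g\in S$, compare $O$ with $gOg^{-1}$. We obtain a $k$-automorphism $\beta$ of $\mathbf H$ such that $\operatorname{int}(g)\circ\varphi=\varphi\circ\beta$. It preserves each geometric conjugacy class of parabolic subgroups, so it acts trivially on the Dynkin diagram. Since $\mathbf H$ is adjoint, $\beta=\operatorname{int}(h)$ for some $h\in H$, and then $g=\varphi(h)$. Thus $S\subset\varphi(H)$. As $S$ is unbounded, $\mathbf H$ is isotropic.

The preimage $\widetilde S$ of $S$ in $\widetilde{\mathbf H}(k)$ is open. Suppose that it is compact. Its fixed point set in $\mathcal B(\mathbf H,k)$ is then non-empty, and it is bounded because a Zariski dense subgroup fixes no point at infinity. But this set is preserved by the unbounded group $\varphi^{-1}(S)$, a contradiction.

Now every proper open subgroup of $\widetilde{\mathbf H}(k)$ is compact, by the theorem of Tits [Pr] and the solution of the Kneser–Tits problem over local fields [PR]. Hence $\widetilde S=\widetilde{\mathbf H}(k)$. $\square$

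### 3.2. The boundary of an invariant convex set

**Theorem 3.2.** — *Let $\Gamma\subset G$ be large, and let $C\subset X$ be a non-empty $\Gamma$-invariant closed convex subset. There is a partition $\{1,\dots,n\}=B_1\sqcup\dots\sqcup B_m$ such that the cone $\Sigma$ over $\partial C$ is a product of non-zero cones $\Sigma_j\subset\mathcal V_{B_j}$, each of one of the following kinds.*

(i) *$\Sigma_j$ is the cone over a set of pairwise opposite points of the same type.*

(ii) *$\Sigma_j$ is the cone over $\partial Y$ for a quasi-model of $G_{B_j}$ with $\operatorname{rank}_k\mathbf H\geqslant2$, and the projection of $\Gamma$ to $G_{B_j}$ lies in $\varphi(H)$.*

***Proof.*** The attracting point of a hyperbolic element of $\Gamma$ lies in $\partial C$. By Lemma 1.2, $\Sigma$ has non-zero projection on every factor. The sets $B_j$ of Proposition 2.3 therefore form a partition. If $\dim E_j=1$, we are in case (i) by Theorem 2.2.

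Assume $\dim E_j\geqslant2$. The stabilizer $S$ of $\Sigma_j$ in $G_{B_j}$ is closed and large, and it projects injectively to each factor.

The unit vectors of $\Sigma_j$ of a fixed regular type form a compact set for the cone topology. This set is infinite by Lemma 1.1, and homogeneous under $S$ by Proposition 2.4. It has no isolated point, so it is uncountable by Baire's theorem. Hence $S$ is not discrete, and Proposition 3.1 gives $\varphi(H^+)\subset S\subset\varphi(H)$.

Let $\Sigma_Y$ be the cone over $\partial Y$. The convex cone $\Sigma_j\cap\Sigma_Y$ is $S$-invariant. It is non-zero: if $\gamma\in\Gamma$ is hyperbolic on $X_{B_j}$, it contains the projection of the attracting point of $\gamma$.

Both $\Sigma_j$ and $\Sigma_Y$ are irreducible buildings on which $S$ acts chamber-transitively, preserving types. In either one, the intersection meets each apartment in a non-zero convex cone invariant under an irreducible reflection group. Such a cone is the whole apartment. Therefore $\Sigma_j=\Sigma_Y$. $\square$

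### 3.3. Proof of Theorem 1

We have $n=1$. By Theorem 3.2, we may assume that $\partial C=\partial Y$ and $\Gamma\subset\varphi(H)$, with $\operatorname{rank}_k\mathbf H\geqslant2$. This excludes case (i). We must bound the Hausdorff distance between $C$ and $Y$.

Every point of $Y$ lies on a ray of $Y$ issuing from a fixed base point, and this ray is asymptotic to a ray of $C$ issuing from a fixed base point. So $Y$ lies in a bounded neighbourhood of $C$. The other direction takes two steps.

*First step: the sets $hC$, for $h\in\varphi(H^+)$, all contain the same lines.* Let $D$ be closed and convex with $\partial D=\partial Y$. For $\xi\in\partial Y$, let $D_\xi$ be the set of germs at infinity of the rays of $D$ ending at $\xi$.

A line with ends $\xi,\xi'\in\partial Y$ lies in $D$ if and only if its germ at $\xi$ belongs to $D_\xi$. By 1.2, the set $D_\xi$ thus determines $D_{\xi'}$, by a rule which does not depend on $D$. Two points of $\partial Y$ of the same type have a common opposite in $\partial Y$, by Lemma 1.1. Hence $D_\xi$ determines $D_\zeta$ for every $\zeta$ of the same type as $\xi$.

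Let $u$ be a root element, attached to a half-flat $a$. If $\zeta$ is interior to $a$, then $u\in U_\zeta$, so $(uC)_\zeta=C_\zeta$. Since $W_E$ is irreducible, every type of $\partial Y$ occurs in the interior of $a$. So $C$ and $uC$ have the same germs everywhere, and they contain the same lines.

The root elements generate a non-trivial normal subgroup of the stabilizer $S$ of $\partial Y$. By Tits' simplicity theorem [T1], any non-trivial subgroup of $H$ normalized by $H^+$ contains $H^+$. This proves the first step.

*Second step.* Suppose that $x_q\in C$ and $d(x_q,Y)\to\infty$. Choose $h_q\in\varphi(H^+)$ such that the nearest points of $h_qx_q$ in $Y$ stay bounded. Passing to a subsequence, the points $h_qx_q$ converge to some $\eta\in\partial X$. The segments joining them to $Y$ converge to a ray along which the distance to $Y$ is unbounded, so $\eta\notin\partial Y$.

Fix a point $o$ on a line of $C$. By the first step, $[o,h_qx_q]\subset h_qC$. These segments converge to $[o,\eta)$.

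The Tits distance is lower semicontinuous, so some $\xi\in\partial Y$ is closest to $\eta$. Their distance is less than $\pi$, since the points opposite to $\eta$ all have the same type, whereas $\partial Y$ has positive dimension. Choose $\xi'\in\partial Y$ opposite to $\xi$, and define $L(y)$ as in 1.2. For $y\in h_qC$ we have $L(y)\subset h_qC$, hence $L(y)\subset C$. By continuity, $L(y)\subset C$ for all $y\in[o,\eta)$.

Choose an apartment $A$ containing a subray of $[o,\eta)$, with $\xi\in\partial A$. The lines of $A$ directed towards $\xi$ through this subray fill a half-plane, whose boundary contains the arc $[\xi,\eta]$. By 1.2, the image of this half-plane under some $u\in U_\xi$ lies in $C$. Thus $u[\xi,\eta]\subset\partial Y$. But $u$ fixes an initial part of $[\xi,\eta]$, which contradicts the choice of $\xi$. $\square$

**Corollary 3.3.** — *Assume $K=\mathbb Q_p$. In case (ii) of Theorem 1 we have $C=X$. In particular, a discrete Zariski dense subgroup of $\mathbf G(\mathbb Q_p)$ containing $\mathbb Z^2$ preserves no non-empty proper closed convex subset of $X$.*

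***Proof.*** Here $k=K$ and $\varphi$ is an isomorphism, so $\partial C=\partial X$. Given an apartment $A$, the set $C$ contains a line whose ends are interior to two opposite chambers of $\partial A$. Such a line lies in $A$. Since $C$ meets $A$ and $\partial A\subset\partial C$, we get $A\subset C$. The second assertion follows from the flat torus theorem [BH, II.7.1], applied in $C$. $\square$

## 4. Convex cocompact groups

In this section we prove Theorems 2 and 3, and we recall why free factors cannot be excluded.

### 4.1. Proof of Theorems 2 and 3

Let $\Gamma$ be large and discrete, acting cocompactly on $C$. We keep the notation of Theorem 3.2. Let $C_j\subset X_{B_j}$ and $S_j\subset G_{B_j}$ be the closures of the projections of $C$ and $\Gamma$. The group $S_j$ acts properly and cocompactly on $C_j$.

*First step: $\Gamma$ is a uniform lattice in $\prod_jS_j$.* Fix $o\in C$. For $\xi\in\mathcal V$, let $o+\xi$ be the point at distance $|\xi|$ from $o$ in the direction $\xi$. It is computed componentwise, and it lies in $C$ if $\xi\in\Sigma$.

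A non-compact, proper, cocompact CAT(0) space is almost geodesically complete [GO]. So there is a constant $R$ such that every point of $C$ is within $R$ of $o+\Sigma$. Since $\Sigma=\prod_j\Sigma_j$, the product $\prod_jC_j$ lies in a bounded neighbourhood of $C$. Hence $\Gamma$ acts cocompactly on this product, which proves the claim. It also follows that $\Sigma_j$ is the cone over $\partial C_j$.

*Second step: the groups $S_j$.* There are three cases.

(a) *$S_j$ is not discrete.* By Propositions 2.3 and 3.1, it is a cocompact subgroup of $\varphi(H)$ for some quasi-model.

(b) *$S_j$ is discrete and $\dim E_j\geqslant2$.* Theorem 3.2 gives $S_j\subset\varphi(H)$ and $\partial Y=\partial C_j$. As at the beginning of 3.3, $Y$ lies in a bounded neighbourhood of $C_j$. So $S_j$ acts cocompactly on $Y$, and it is a uniform lattice in $\varphi(H)$.

(c) *$S_j$ is discrete and $\dim E_j=1$.* Then $C_j$ contains no Euclidean plane, so it is Gromov hyperbolic [BH, III.H.1.5]. Its boundary consists of points of a single type. It thus embeds in a product of flag varieties over local fields, and is totally disconnected. A hyperbolic group with totally disconnected boundary is virtually free [KB, §8], so $S_j$ is virtually free.

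For $n=1$ we have $S_1=\Gamma$, and cases (b) and (c) prove Theorem 2.

*Third step: the factors of kind (c) split off.* Let $S_j$ be such a factor, and set $M=\prod_{h\neq j}S_h$. Since $M$ is open in $S_j\times M$, the group $N=\Gamma\cap M$ is a uniform lattice in $M$. It is finitely generated, because it acts properly and cocompactly on $\prod_{h\neq j}C_h$.

For $i\notin B_j$, the $i$-th projection of $N$ is unbounded and is normalized by a Zariski dense group. It is therefore Zariski dense. So $N$ has trivial centralizer in $M$, and, being discrete and finitely generated, it has discrete normalizer. This normalizer contains the projection of $\Gamma$ to $M$, in which $N$ then has finite index. Hence $(\Gamma\cap S_j)\times N$ has finite index in $\Gamma$, and $\Gamma\cap S_j$ has finite index in $S_j$.

Number the factors of kind (c) from $1$ to $l$. Choose a free subgroup $F_j$ of finite index in each $\Gamma\cap S_j$, and set $\Gamma_0=\Gamma\cap\prod_{j>l}S_j$. Then $\Gamma_0$ is a uniform lattice in the open subgroup $\prod_{j>l}S_j$, hence in $\prod_{j>l}\varphi_j(H_j)$. The product $F_1\times\dots\times F_l\times\Gamma_0$ is cocompact in $\prod_jS_j$, so it has finite index in $\Gamma$.

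Conversely, such a product acts cocompactly on the product of the convex sets attached to the $F_j$ and of the buildings $Y_j$ given by Lemma 1.3. $\square$

### 4.2. Free examples

Zariski dense free convex cocompact subgroups exist in every $\mathbf G(K)$. We claim no novelty for this (compare [Q] and [Ba]), and include a construction to show that both cases of Theorem 2 occur.

The tree of a Levi subgroup of semisimple rank one embeds in $X$ as a convex subset. The derived group of this Levi subgroup contains a Schottky group $F$, free of rank $\dim\mathbf G$, which acts freely and cocompactly on a subtree $T$. Choose a compact subset $D\subset T$ whose interior has translates covering $T$.

The pointwise stabilizer of $D$ is open. So any homomorphism $\rho:F\to\mathbf G(K)$ close enough to the inclusion satisfies $\rho(g)|_D=g|_D$ for the finitely many $g$ with $gD\cap D\neq\varnothing$. The formula $gx\mapsto\rho(g)x$, for $x\in D$, then defines an equivariant local isometry $T\to X$. Local geodesics of $X$ are geodesics, so this is an isometric embedding with convex image. Hence $\rho(F)$ is free and convex cocompact.

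We choose the images of the generators one after another. As long as the previous ones generate a group with proper Zariski closure, we require that no non-trivial power of the next one lies in this closure. This is possible by Baire's theorem, since power maps are dominant. The dimension of the closure increases at each such step, so $\rho(F)$ is Zariski dense.

## References

[AB] P. Abramenko and K. S. Brown, *Buildings: theory and applications*, Graduate Texts in Math. 248, Springer, 2008.

[Ba] A. Balser, *Convex rank 1 subsets of Euclidean buildings (of type $A_2$)*, Geom. Dedicata **131** (2008).

[BH] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BoT] A. Borel and J. Tits, *Groupes réductifs*, Publ. Math. IHÉS **27** (1965), 55–150.

[Bou] N. Bourbaki, *Groupes et algèbres de Lie*, chapitres IV–VI, Hermann, 1968.

[BT1] F. Bruhat and J. Tits, *Groupes réductifs sur un corps local, I*, Publ. Math. IHÉS **41** (1972), 5–251.

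[BT2] F. Bruhat and J. Tits, *Groupes réductifs sur un corps local, II*, Publ. Math. IHÉS **60** (1984).

[GO] R. Geoghegan and P. Ontaneda, *Boundaries of cocompact proper CAT(0) spaces*, Topology **46** (2007), 129–137.

[KB] I. Kapovich and N. Benakli, *Boundaries of hyperbolic groups*, Contemp. Math. **296** (2002), 39–93.

[KL] B. Kleiner and B. Leeb, *Rigidity of invariant convex sets in symmetric spaces*, Invent. Math. **163** (2006), 657–676.

[Le] B. Leeb, *A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry*, Bonner Math. Schriften 326, 2000.

[Ma] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[Pi] R. Pink, *Compact subgroups of linear algebraic groups*, J. Algebra **206** (1998), 438–504.

[Pr] G. Prasad, *Elementary proof of a theorem of Bruhat–Tits–Rousseau and of a theorem of Tits*, Bull. Soc. Math. France **110** (1982), 197–202.

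[PR] G. Prasad and M. S. Raghunathan, *On the Kneser–Tits problem*, Comment. Math. Helv. **60** (1985), 107–121.

[Q] J.-F. Quint, *Groupes convexes cocompacts en rang supérieur*, Geom. Dedicata **113** (2005), 1–19.

[Ro] G. Rousseau, *Immeubles des groupes réductifs sur les corps locaux*, thèse, Publ. Math. d'Orsay, 1977.

[RTW] B. Rémy, A. Thuillier and A. Werner, *Bruhat–Tits theory from Berkovich's point of view. I. Realizations and compactifications of buildings*, Ann. Sci. École Norm. Sup. **43** (2010), 461–554.

[T1] J. Tits, *Algebraic and abstract simple groups*, Ann. of Math. **80** (1964), 313–329.

[T2] J. Tits, *Free subgroups in linear groups*, J. Algebra **20** (1972), 250–270.

[T3] J. Tits, *Buildings of spherical type and finite BN-pairs*, Lecture Notes in Math. 386, Springer, 1974.
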